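# Hyperbolicity of adjoint linear systems on singular varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an $n$-dimensional projective variety with klt singularities and $K_X$ Cartier, and let $L_1,\dots,L_m$ be ample Cartier divisors. We prove that if $m\ge 3n+O((n\log n)^{2/3})$, then a very general member of $|K_X+L_1+\dots+L_m|$ is algebraically hyperbolic and all of its subvarieties are of general type. The coefficient $3$ is optimal, and it drops to $2$ away from curves of small degree. For Gorenstein toric varieties with $n\geq 4$, we obtain the optimal bound $m\ge 3n-1$.

## 1. Introduction

A projective variety is *algebraically hyperbolic* if $2g(C)-2\ge\varepsilon\deg C$ for some $\varepsilon>0$ and all curves $C$ on it, where $g$ is the geometric genus [Dem97]. Conjecturally, this happens exactly when all of its subvarieties are of general type. We call a linear system *strongly hyperbolic* if a very general member has both properties.

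On $\mathbb P^n$ with $n\ge4$, the system $|\mathcal O(d)|$ is strongly hyperbolic if and only if $d\ge 2n-2$. This is the outcome of work that began with Clemens, Ein and Voisin [Cle86, Ein88, Voi96] and was completed in [LZ26, GB26]. Moraga and Yeong proposed an extension to other ambient varieties.

**Conjecture 1.1** ([MY24]). *If $L$ is an ample Cartier divisor on a smooth projective variety $X$ of dimension $n\ge2$, then a very general member of $|K_X+(3n+1)L|$ is algebraically hyperbolic.*

Their main theorem proves this for smooth toric varieties. For Gorenstein toric varieties it gives hyperbolicity only outside a proper closed subset, except in dimension three, where they treat $|K_X+9L|$ completely. They also ask whether $(3n+1)L$ can be replaced by a sum of different ample divisors. Later papers treat spherical varieties [KS25], varieties with positive tangent bundle [IMRY25], abelian varieties [Cau25] and weighted projective spaces [Wan25].

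Our first theorem needs no group action and no positivity of the tangent bundle. It allows singularities, its hypothesis is numerical, and it controls subvarieties of every dimension. Put $\theta_n=(n\log n)^{2/3}$.

**Theorem 1.2.** *There is an absolute constant $c$ with the following property. Let $(X,\Delta)$ be a projective klt pair of dimension $n\ge2$. Let $L$ be an ample $\mathbb Q$-divisor with $L^{\dim T}\cdot T\ge1$ for all subvarieties $T$, and let $E\equiv K_X+\Delta+mL$ be a Cartier divisor. If*
$$m\ge 3n+c\,\theta_n,$$
*then $|E|$ is base point free and strongly hyperbolic. More precisely, if $W'$ is a resolution of a positive-dimensional subvariety $W$ of a very general member, then $K_{W'}-L$ is pseudoeffective.*

The average $L=(L_1+\dots+L_m)/m$ of ample Cartier divisors satisfies the hypothesis. So Theorem 1.2 answers the question of Moraga and Yeong up to a term of lower order. The bound improves away from curves of small degree.

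**Theorem 1.3.** *Let $X,\Delta,L,E,c$ be as in Theorem 1.2, and let $\delta,\rho\ge1$. Assume only that*
$$m\ge n+\max\{n,\ n/\delta+n/\rho\}+c\,\theta_n .$$
*Let $\Sigma$ be the union of the curves of $L$-degree $<\delta$ and the rational curves of $L$-degree $<\rho$ on $X$. Then $|E|$ is base point free, and $K_{W'}-L$ is pseudoeffective for every positive-dimensional subvariety $W\not\subset\Sigma$ of a very general member.*

The set $\Sigma$ is closed, and Theorem 1.2 is the case $\delta=\rho=1$. Suppose that $L$ is Cartier. If $X$ contains no rational curve of degree one, then $|E|$ is strongly hyperbolic for $m\ge\frac52n+c\theta_n$. If $X$ contains no curve of degree one, then $m\ge2n+c\theta_n$ suffices. For large $n$, both bounds are below the one in Conjecture 1.1.

On toric varieties there is no error term.

**Theorem 1.4.** *Let $X$ be a projective toric variety of dimension $n\ge2$, and let $H$ be a Cartier divisor on $X$.*

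1. *If $X\not\simeq\mathbb P^n$ is Gorenstein and $H\cdot R\ge3n-1$ for every invariant curve $R$, then $|K_X+H|$ is strongly hyperbolic.*
2. *If $H\cdot R\ge 2n$ for every invariant curve $R$, then $|H|$ is strongly hyperbolic, whatever the singularities of $X$.*

Together with the results on $\mathbb P^n$, this shows that $|K_X+L_1+\dots+L_{3n-1}|$ is strongly hyperbolic on every Gorenstein projective toric variety of dimension $n\ge4$. The number $3n-1$ is optimal. We have not been able to reach it in Theorem 1.2 (see Section 6).

We outline the proof of Theorem 1.3. The variational method of Clemens, Ein and Voisin reduces it to a lower bound for the degrees of certain quotients of $H^0(X,E)\otimes\mathcal O_C$, for curves $C\to X$. The same degrees play a central role for $\mathbb P^n$ in [GHX26]. To bound them, we construct singular divisors on $X\times C$. Either these separate many points of the graph of $C$, or they have a log canonical center of dimension at most two containing the graph. In the second case we use Bogomolov's inequality, in a higher rank version of Reider's method [Rei88].

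The main source of our construction is OpenAI's proof of Fujita's freeness conjecture [OAI26]. From it we take the ideas of minimizing an exponential average over bases and valuations, and of controlling the center by the Brunn–Minkowski inequality. We need a version for singular pairs, non-closed points and many auxiliary points, which we prove in full. We also use the method of Angehrn and Siu [AS95], and we apply the summation formula in the manner of Xu and Zhuang [XZ21].

## 2. Preliminaries

We work over $\mathbb C$ and often omit pullbacks from the notation. A prime, as in $W'$, denotes a resolution.

### 2.1. Spreading out subvarieties

Let $X$ be a projective variety, $L$ an ample $\mathbb Q$-divisor, $E$ a base point free Cartier divisor, and $V=H^0(X,E)$.

**Definition 2.1.** A positive-dimensional subvariety $W$ is *$L$-positive* if $K_{W'}-L$ is pseudoeffective. Given a morphism $\nu\colon C\to X$, an *evaluation quotient* is a quotient bundle $V\otimes\mathcal O_C\to F$ through which the evaluation $V\otimes\mathcal O_C\to\nu^*E$ factors.

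An $L$-positive variety is of general type, and an $L$-positive curve satisfies $2g-2\ge L\cdot W$. Thus $|E|$ is strongly hyperbolic if all positive-dimensional subvarieties of a very general member are $L$-positive.

**Proposition 2.2.** *Let $W$ be a positive-dimensional subvariety of a very general member of $|E|$. There is a subvariety $Z\supsetneq W$ of $X$ such that $W$ is $L$-positive as soon as the following hold for some $a\geq 0$.*

1. *$K_{Z'}+aL$ is pseudoeffective.*
2. *There is a dense open $U\subset W$ such that $\deg F\ge(a+1)\deg\nu^*L$ whenever $\nu\colon C\to W$ is a nonconstant map from a smooth projective curve meeting $U$, and $F$ is an evaluation quotient of rank less than $\dim Z$.*

*Proof.* Let the data be defined over a countable algebraically closed field $k_0$. Take an equation $s\in V$ that is generic over $k_0$, and put $b=(s,[W])\in V\times\operatorname{Hilb}(X)$. Adjoin to $k_0$ a transcendence basis of $k_0(b)/k_0(s)$, and let $k_1$ be the algebraic closure of the resulting field. Then $s$ is generic over $k_1$, and the $k_1$-closure $B$ of $b$ is étale over $V$ at $b$.

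Let $Z$ be the $k_1$-closure of $W$. It is larger than $W$, because $s$ does not vanish identically on any $k_1$-subvariety. After shrinking $B$, we have a smooth projective family $\mathcal W\to B$ with fiber $W'$ over $b$, and a dominant morphism $g\colon\mathcal W\to Z'$, all over $k_1$.

The differential of $g$ induces a generically surjective map
$$\xi\colon V\otimes\mathcal O_{W'}=N_{W'/\mathcal W}\longrightarrow g^*T_{Z'}/T_{W'}.$$
Differentiating the equation of the universal hypersurface shows that evaluation equals $-ds\circ\xi$. After blowing up $W'$, the kernel of $\xi$ at the generic point extends to a subbundle. It defines an evaluation quotient $F$ of rank $\dim Z-\dim W$. Taking determinants, we find that
$$K_{W'}-g^*K_{Z'}-\det F$$
is effective.

The variety $g(W')$ lies in no divisor of $Z'$ defined over $k_1$. Hence (1) implies that $g^*K_{Z'}+aL$ is pseudoeffective on $W'$. A divisor that is nonnegative on all covering families of curves is pseudoeffective [BDPP13]. So (2) implies that $\det F-(a+1)L$ is pseudoeffective. Adding the three classes gives the result. ∎

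**Lemma 2.3.** *If every rational curve in $Z$ through a general point has $L$-degree at least $\rho$, then $K_{Z'}+\frac{\dim Z+1}{\rho}L$ is pseudoeffective.*

*Proof.* Otherwise this class is negative on a covering family of curves $C$ [BDPP13]. By the optimal form of bend-and-break [JLR25], every point of $C$ lies on a rational curve $R$ with
$$L\cdot R\le(\dim Z+1)\frac{L\cdot C}{-K_{Z'}\cdot C}<\rho .$$
This is a contradiction. ∎

### 2.2. Singularities of pairs

A pair $(\mathcal X,B)$ consists of a normal projective variety and an effective $\mathbb Q$-divisor with $K_{\mathcal X}+B$ $\mathbb Q$-Cartier. We write $\mathcal J$ for multiplier ideals, and we count $\mathcal X$ itself as an lc center. The point $x$ below need not be closed. We use five standard facts.

**(P1) Openness.** Let $\mathfrak a_{i,\tau}$ be algebraic families of ideals and let $c_i\in\mathbb Q_{\ge0}$. The set of $(y,\tau)$ such that $(\mathcal X,B+\prod\mathfrak a_{i,\tau}^{c_i})$ is not lc at $y$ is closed. It is constructible by generic resolution, and stable under specialization by inversion of adjunction [Kaw07].

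**(P2) Minimal centers.** A pair that is lc at $x$ has a smallest lc center through $x$ [Fuj11, Theorem 9.1]. Suppose that $(\mathcal X,B)$ is klt and that $(\mathcal X,B+D)$ is lc at $x$, with minimal center $T\ne\mathcal X$. We can replace $D$ by $(1-\epsilon)D+\epsilon'G$ so that the pair remains lc at $x$ and has only one lc place whose center contains $x$, this center being $T$. Here $G$ is effective in a prescribed ample class, and $\epsilon,\epsilon'$ are arbitrarily small. This is *tie breaking* [Kol07, §8.7].

**(P3) Summation formula** [Tak06, JM08]. On a klt pair,
$$\mathcal J\Big(\big(\textstyle\sum\mathfrak a_i\big)^t\Big)=\sum_{t_i\geq 0,\ \sum t_i=t}\mathcal J\Big(\prod\mathfrak a_i^{t_i}\Big).$$

**(P4) Direct images.** Let $\pi\colon\mathcal X\to C$ be a surjection onto a smooth curve, and let $M$ be Cartier with $M-(K_{\mathcal X/C}+B)$ nef and big. Then $R^1\pi_*(M\otimes\mathcal J(B))=0$ by Nadel vanishing. Moreover, every quotient sheaf of $\pi_*(M\otimes\mathcal J(B))$ has nonnegative degree, by [HPS18, Theorem 21.1] on a log resolution.

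**(P5) Canonical bundle formula** [Kaw98, Amb04]. Let $g\colon S\to T$ be a surjection of projective varieties with connected general fiber. Suppose that $S$ is smooth, that $B_S$ is a $\mathbb Q$-divisor with snc support, and that $K_S+B_S\sim_{\mathbb Q}g^*G$. Assume that the horizontal coefficients of $B_S$ are less than one and that $g_*\mathcal O_S(-\lfloor B_S\rfloor)$ has rank one. Then on some resolution $T'$,
$$G\sim_{\mathbb Q}K_{T'}+B_{T'}+M,$$
where $B_{T'}$ has snc support and $M$ is nef. Moreover, the direct image of $\mathcal O_{T'}(-\lfloor B_{T'}\rfloor)$ on $T$ lies in $g_*\mathcal O_S(-\lfloor B_S\rfloor)$. This last assertion is inversion of adjunction [Amb04, Theorem 3.1]: since $(T',\{B_{T'}\})$ is klt, subtracting the pullback of $\lfloor B_{T'}\rfloor$ from a crepant model of $(S,B_S)$ gives a sub-klt pair.

## 3. Hyperbolicity in toric varieties

The following lemma is a variant of the positivity results for syzygy bundles in [HMP10].

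**Lemma 3.1.** *Let $X$ be a projective toric variety, $E$ a nef Cartier divisor, and $L$ a $\mathbb Q$-Cartier divisor of degree at least one on every invariant curve. Every evaluation quotient $F$ of rank $r$ on a curve $\nu\colon C\to X$ satisfies*
$$\deg F\ge\deg\nu^*(E-(r-1)L).$$

*Proof.* Let $M_E=\ker(V\otimes\mathcal O_X\to E)$. Let $\mathbb G$ be the Grassmann bundle of its rank $r-1$ quotients, with universal quotient $Q$. The kernel of $F\to\nu^*E$ is a quotient of $\nu^*M_E$, so it suffices to show that $\det Q+(r-1)L$ is nef on $\mathbb G$.

The torus acts on $\mathbb G$, and every curve degenerates to a sum of invariant curves. An invariant curve of $\mathbb G$ maps into an invariant curve $R\simeq\mathbb P^1$ of $X$. Since $V\to H^0(R,E)$ is surjective, $M_E|_R$ is a sum of copies of $\mathcal O$ and $\mathcal O(-1)$. Thus $\det Q+(r-1)L$ is nef over $R$. ∎

*Proof of Theorem 1.4.* In (1), put $L=H/(3n-1)$ and $E=K_X+H$. In (2), put $L=H/(2n)$ and $E=H$. By degeneration, $L$ has degree at least one on every curve. Take $W$ and $Z$ as in Proposition 2.2. The relevant ranks satisfy $r\le n-1$.

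In (2), Lemma 3.1 gives $\deg F\ge(n+2)\deg\nu^*L$, and Lemma 2.3 allows $a=n+1$.

In (1), we use Fujino's theorem: on a toric variety $X\not\simeq\mathbb P^n$, the divisor $K_X+D$ is nef if $D$ has degree at least $n$ on all invariant curves [Fuj03, Pay06]. So $K_X+nL=E-(2n-1)L$ is nef. In particular $E$ is base point free, and Lemma 3.1 gives $\deg F\ge(n+1)\deg\nu^*L$. We may take $a=n$. For $Z\ne X$ this follows from Lemma 2.3. For $Z=X$ it holds because $K_X+nL$ is nef and $X$ has canonical singularities.

In both cases $W$ is $L$-positive. ∎

## 4. Cutting down log canonical centers

In this section $(\mathcal X,B)$ is a pair of dimension $N$, and $x$ is a point of $\mathcal X$. We fix $p\ge1$ closed points $P_1,\dots,P_p$ in the closure of $x$. An effective $\mathbb Q$-Cartier divisor $D$ is *separating* if $(\mathcal X,B+D)$ is lc at $x$ but at none of the $P_i$.

**Proposition 4.1.** *Assume that $(\mathcal X,B)$ is klt at $x$, and let $0\le e\le\sigma$ be integers. Let $H,H_{e+1},\dots,H_\sigma$ be ample $\mathbb Q$-divisors such that every $d$-dimensional subvariety $T\ni x$ satisfies*
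$$H^d\cdot T>p\,(N+N/d)^d\quad\text{if }d>\sigma,\qquad H_d^d\cdot T>p\,d^d\quad\text{if }e<d\le\sigma .$$
*Then there is an effective $D\sim_{\mathbb Q}H+\sum H_d$ such that $(\mathcal X,B+D)$ is lc at $x$, and either $D$ is separating or the minimal lc center through $x$ has dimension at most $e$.*

The proof uses two lemmas. The first lowers the dimension of the center by a large amount in one step.

**Lemma 4.2.** *Assume that $(\mathcal X,B)$ is klt at $x$, and let $H$ be an ample $\mathbb Q$-divisor. There is an effective $D\sim_{\mathbb Q}H$ such that $(\mathcal X,B+D)$ is lc at $x$ and one of the following holds.*

1. *$D$ is separating.*
2. *Some lc center $T\ni x$, of dimension $d$, satisfies $d=0$ or $H^d\cdot T\le p\,(N+N/d)^d$.*

*Proof.* Choose $j_0$ with $j_0H$ very ample, and put $R_l=H^0(\mathcal X,lj_0H)$. Let $k$ be a large integer, to be chosen in Step 3 in terms of $\mathcal X,H,j_0,p$ only. Put $q=kj_0$. We write $A(v)$ for the log discrepancy of a valuation $v$ with respect to $(\mathcal X,B)$.

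*Step 1: an extremal basis.* For a basis $\mathbf s=(s_i)$ of $R_k$, put $D_i=\operatorname{div}(s_i)/q$. Let $\Pi(\mathbf s)$ be the set of probability vectors $\mu$ such that $(\mathcal X,B+\sum\mu_iD_i)$ is lc at $x$. This is a rational polytope. Some $s_i$ does not vanish at $x$, so there is a $\mu$ with positive entries for which the pair is even klt at $x$. Define
$$\eta(\mathbf s)=\max_{\mu\in\Pi(\mathbf s)}\Big(-\sum\mu_i\log\mu_i\Big).$$
By generic resolution and Noetherian induction on the variety of bases, only finitely many polytopes occur. Fix a basis $\mathbf s$ minimizing $\eta$.

For any basis $\mathbf s'$ and any valuation $v$ whose center contains $x$, the concavity of the logarithm gives
$$\eta(\mathbf s')\le\log\sum e^{-v(D_i')}+A(v).\tag{4.1}$$
If equality holds, then the maximizing vector $\mu$ is proportional to $(e^{-v(D_i')})$, and $v(\sum\mu_iD_i')=A(v)$.

*Step 2: an extremal valuation.* Take a log resolution $\widetilde{\mathcal X}$ of $(\mathcal X,B+\sum D_i)$. Let $S_l$ be those components of its snc divisor whose images contain $x$. By Lagrange duality there are $c_l\ge0$ with
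$$\eta(\mathbf s)=\log\sum e^{-\lambda_i}+a,\qquad\lambda_i=\sum_l c_l\operatorname{ord}_{S_l}(D_i),\qquad a=\sum_l c_lA(S_l).$$
We claim that there is a monomial valuation $v$ on $\widetilde{\mathcal X}$, possibly trivial, whose center contains $x$, such that $v(D_i)\ge\lambda_i$ for all $i$ and $A(v)\le a$.

We may assume that some $\lambda_i$ is positive. The monomial valuations with center containing $x$ and bounded log discrepancy form a compact set, so we may also assume that the $c_l$ are rational. For a sufficiently divisible integer $b$, put
$$\mathfrak a=\sum_{\lambda_i>0}\mathcal O(-bD_i/\lambda_i).$$
If $t_i\geq 0$ and $\sum t_i=a$, then $G=\sum t_iD_i/\lambda_i$ satisfies $\sum c_l\operatorname{ord}_{S_l}(G)=\sum c_lA(S_l)$. Hence $(\mathcal X,B+G)$ is not klt at $x$. By (P3), neither is $(\mathcal X,B+\mathfrak a^{a/b})$. So some multiple $v$ of a divisorial valuation, with center containing $x$, has $v(\mathfrak a)=b$ and $A(v)\le a$.

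Replace $v$ by the monomial valuation with the same values on the components of the snc divisor. This preserves each $v(D_i)$, does not increase $A(v)$, and can only enlarge the center. The claim follows.

Let $T$ be the center of $v$ on $\mathcal X$, and let $\mu$ be the probability vector proportional to $(e^{-v(D_i)})$. By the minimality of $\eta(\mathbf s)$, equality holds in (4.1) for every basis $\mathbf s'$ with $v(s_i')\ge v(s_i)$ for all $i$. In particular, $\mathbf s$ is adapted to the filtration of $R_k$ by $v$. We order adapted bases by decreasing value of $v$.

For *every* adapted basis $\mathbf s'$, the pair $(\mathcal X,B+\sum\mu_iD_i')$ is therefore lc at $x$ and has $T$ as an lc center. Both properties persist when $\mu$ is replaced by a nearby rational point of the smallest face of $\Pi(\mathbf s')$ containing it. So does the failure to be lc at a given point.

Thus we are done unless $d=\dim T\ge1$ and $H^d\cdot T>p(N+N/d)^d$. Assume this. It remains to find an adapted basis for which the pair is lc at none of the $P_i$.

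*Step 3: counting leading exponents.* Let $S$ be the center of $v$ on $\widetilde{\mathcal X}$, and let $\mathbb K=\mathbb C(\operatorname{Sym}^pS)$. There is a closed point $y\in S_{\mathbb K}$ of degree $p$ whose geometric points are $p$ independent generic points of $S$. Let $z\in T_{\mathbb K}$ be its image.

Choose regular parameters $(u,w',w)$ of $\widetilde{\mathcal X}_{\mathbb K}$ at $y$ as follows. The $u$'s define the components of the snc divisor containing $S$. The functions $w_1,\dots,w_d$ come from $\mathcal X_{\mathbb K}$ and restrict to regular parameters of $T_{\mathbb K}$ at $z$. Write monomials as $(u,w')^\beta w^\alpha$, and let $\lambda(\beta)$ be their $v$-weight. Order the exponents first by $\lambda(\beta)$, then by $|\alpha|$, then lexicographically.

The smallest exponent in the expansion of a section defines a filtration of $R_l\otimes\mathbb K$ refining that of $v$. Let $g_l(\beta,\alpha)$ be the $\mathbb K$-dimensions of its graded pieces. Leading coefficients lie in the residue field of $y$, which has degree $p$. Hence $g_l\le p$, and
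$$g_{l+l'}(\beta+\beta',\alpha+\alpha')\ge\max\{g_l(\beta,\alpha),\,g_{l'}(\beta',\alpha')\}\tag{4.2}$$
whenever both numbers on the right are positive. Put
$$G_l(\beta)=\sum_\alpha g_l(\beta,\alpha),\qquad Z_l=\sum_\beta e^{-\lambda(\beta)/q}G_l(\beta).$$
Let $e_d=\lfloor p\,j_0^d(N+N/d)^d\rfloor+1$. Take an integer $j>e_d$ and put $k'=k+j+2pN$. We need three estimates.

(i) *We have $G_j(0)\ge e_d(j-e_d)^d/d!$.*

Indeed, $G_j(0)=\dim R_j|_T$. In the embedding by $j_0H$, the degree of $T$ is at least $e_d$. A general projection of $T$ onto a hypersurface gives $\dim R_j|_T\ge\sum_{i=0}^{e_d-1}\binom{j-i+d}{d}$.

(ii) *If $G_k(\beta)>0$, then $G_{k'}(\beta)^{1/d}\ge G_k(\beta)^{1/d}+G_j(0)^{1/d}$.*

The space $R_{2p}$ separates first order jets at $p$ points, so $g_{2pN}(0,\epsilon)>0$ for all $\epsilon\in\{0,1\}^d$. Consider the step functions on $\mathbb R^d_{\ge0}$
$$f_1(\xi)=g_k(\beta,\lfloor\xi\rfloor),\qquad f_2(\xi)=g_j(0,\lfloor\xi\rfloor),\qquad f_3(\xi)=g_{k'}(\beta,\lfloor\xi\rfloor).$$
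By (4.2), $f_3(\xi+\xi')\ge\max\{f_1(\xi),f_2(\xi')\}$ whenever both values are positive. Under this condition the Borell–Brascamp–Lieb inequality with exponent $+\infty$ [Gar02, Theorem 10.1] gives
$$\Big(\int f_3\Big)^{1/d}\ge\Big(\int f_1\Big)^{1/d}+\Big(\int f_2\Big)^{1/d}.$$

(iii) *We have $Z_{k'}\le\kappa Z_k$, where $\kappa=\big(\frac{k'-l_0}{k-l_0}\big)^N$ and $l_0$ depends only on the ring $R=\bigoplus R_l$.*

The ring $R$ is a finite module over a polynomial ring in $N+1$ variables of degree one, generated in degrees at most some $l_0$. By Macaulay's theorem, the Hilbert function of a graded quotient of that polynomial ring, divided by $\binom{l+N}{N}$, is nonincreasing in $l$. Filtering by cyclic modules gives $\dim(R/I)_{k'}\le\kappa\dim(R/I)_k$ for every homogeneous ideal $I$. Apply this to $I=\bigoplus_l\{s\in R_l:v(s)>t\}$ and integrate against $e^{-t/q}dt/q$ over $t\geq 0$.

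Write $\langle\cdot\rangle$ for the average over $\beta$ with weights $e^{-\lambda(\beta)/q}G_k(\beta)/Z_k$. By (ii), $G_{k'}\ge G_k+d\,G_j(0)^{1/d}G_k^{1-1/d}$ wherever $G_k>0$. With (iii) and Jensen's inequality, this gives
$$\langle G_k^{1/d}\rangle\ge\langle G_k^{-1/d}\rangle^{-1}\ge\frac{d\,G_j(0)^{1/d}}{\kappa-1}.$$

Take a basis $(s_i')$ of $R_k\otimes\mathbb K$ adapted to the refined filtration, with decreasing leading exponents $(\beta_i,\alpha_i)$. Among functions on $\mathbb R^d_{\ge0}$ with values in $[0,p]$ and given integral, the mean of $\xi_1+\dots+\xi_d$ is smallest for $p$ times the indicator function of a standard simplex. Applying this to each $f_1$ and using (i), we get
$$\sum\mu_i|\alpha_i|\ \ge\ \frac d{d+1}\Big(\frac{d!}p\Big)^{1/d}\langle G_k^{1/d}\rangle-d\ \ge\ \frac{d^2}{d+1}\Big(\frac{e_d}p\Big)^{1/d}\frac{j-e_d}{\kappa-1}-d .$$
Divide the right side by $k$, let $k\to\infty$, and then let $j\to\infty$. The limit is
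$$\frac{d^2}{(d+1)N}\Big(\frac{e_d}p\Big)^{1/d}>dj_0 .$$
The right side involves neither $v$ nor $T$, apart from $d$. So we can fix $j$ and $k$ in advance, for all $1\le d\le N$, in such a way that
$$\sum\mu_i|\alpha_i|>dq.\tag{4.3}$$

*Step 4: specialization.* Let $\mathfrak b_i$ be the base ideal of $\langle s_1',\dots,s_i'\rangle$. Let $v_\epsilon$ be the monomial valuation obtained from $v$ by giving weight $\epsilon$ to each $w_l$. For small $\epsilon>0$,
$$A(v_\epsilon)=A(v)+\epsilon d,\qquad v_\epsilon(\mathfrak b_i)\ge v(s_i)+\epsilon|\alpha_i| .$$
We have $\sum\mu_iv(s_i)=qA(v)$. By (4.3), the pair $(\mathcal X,B+\prod\mathfrak b_i^{\mu_i/q})$ is therefore not lc at any of the $p$ geometric points of $z$. The same holds for slightly smaller rational exponents.

These points form a generic point of $T^p$, and the variety of complete flags of $R_k$ refining the filtration of $v$ is proper. By (P1), some such flag over $\mathbb C$ gives a pair that is lc at none of $P_1,\dots,P_p$. Any basis adapted to this flag has the required property. ∎

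The second lemma is the step of Angehrn and Siu, with several points.

**Lemma 4.3.** *Assume that $(\mathcal X,B)$ is lc at $x$, with minimal center $T$ of dimension $d\ge1$. Let $H$ be ample with $H^d\cdot T>p\,d^d$. Then there is an effective $D\sim_{\mathbb Q}H$ such that $(\mathcal X,B+D)$ is lc at $x$, and either $D$ is separating or the minimal center through $x$ is smaller than $T$.*

*Proof.* For $k$ large and divisible, fix a linear splitting of the surjection $H^0(\mathcal X,kH)\to H^0(T,kH)$. Given general points $z_1,\dots,z_p\in T$, a dimension count gives a nonzero section on $T$ of multiplicity greater than $kd$ at each of them. Let $kD$ be the divisor of its lift.

The pair $(\mathcal X,B+D)$ is not lc at $z_i$. This is clear if $T=\mathcal X$. Otherwise, take the monomial valuation with weight $1$ on an lc place over $T$ and a small weight $\epsilon$ on $d$ parameters of $T$ at $z_i$. Its log discrepancy is $\epsilon d$, and its value on $D$ is larger.

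By (P1) and the properness of $\mathbb P H^0(T,kH)$, we obtain a divisor $D$ not containing $T$ for which the pair is lc at none of the $P_i$. If it is lc at $x$, we are done.

Otherwise, let $t<1$ be the lc threshold of $D$ at $x$. It is positive because all lc centers through $x$ contain $T$. Both $T$ and some subvariety of $D$ through $x$ are lc centers of $(\mathcal X,B+tD)$, so the minimal center has become smaller. Add to $tD$ a general effective divisor in the class $(1-t)H$. ∎

*Proof of Proposition 4.1.* Apply Lemma 4.2 to $H$. If the result is not separating, the minimal center has dimension at most $\sigma$. While it has dimension $d>e$, apply Lemma 4.3 to $H_d$ and the current pair, and stop if the divisor becomes separating. Each $H_d$ is used at most once. Finally, add general divisors in the unused classes. ∎

## 5. Hyperbolicity in klt varieties

In this section we deduce Theorems 1.2 and 1.3 from the following estimate.

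**Theorem 5.1.** *There is an absolute constant $c_0$ with the following property. Let $X,\Delta,L,E$ be as in Theorem 1.2, but assume only that $m\ge2n+c_0\theta_n$. Then $|E|$ is base point free.*

*Let $\nu\colon C\to X$ be a nonconstant map from a smooth projective curve. Suppose that all curves of $X$ through a general point of $\nu(C)$ have $L$-degree at least $\delta\ge1$. Then every evaluation quotient $F$ of rank $r\le n$ satisfies*
$$\deg F\ge\min\{2n,\ m-n-r/\delta-c_0\theta_n\}\cdot\deg\nu^*L .$$

### 5.1. Fibered surfaces

We first prove a sharp estimate in relative dimension one.

**Lemma 5.2.** *Let $\pi\colon T\to C$ be a fibration of a smooth projective surface, with fiber class $f$ and a section $\Gamma$. Let $\Lambda\equiv H+\Theta$ be an integral divisor, where $H$ is a nef and big $\mathbb Q$-divisor and $\Theta$ has snc support and coefficients in $[0,1)$. Put*
$$b=H\cdot f,\qquad\mathcal V=\pi_*\mathcal O(K_{T/C}+\Lambda),\qquad\mathcal A=\mathcal O(K_{T/C}+\Lambda)|_\Gamma .$$
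*Suppose that the restriction $\mathcal V\to\mathcal A$ is nonzero and factors through a quotient bundle $F$ of rank $r$. Then*
$$\deg F\ge\Big(1-\frac{r+1}b\Big)H\cdot\Gamma .$$

*Proof.* Put $h=H\cdot\Gamma/b$ and $\varphi=\deg F$. We must prove that $\varphi+rh\ge(b-1)h$. By (P4), $F$ is nef.

Replace $F$ by a quotient that minimizes $\varphi+rh$ among those through which the restriction factors. Then every subsheaf of $Q=\ker(F\to\mathcal A)$ has slope at most $-h$. Since $\varphi\ge0$, we may assume that $b>r+1$.

*An extension.* By (P4) and relative duality, $\operatorname{Ext}^1(\mathcal O(\Lambda),\pi^*F)=\operatorname{Hom}(\mathcal V,F)$. So the quotient map defines an extension
$$0\to\pi^*F\to\mathcal G_0\to\mathcal O(\Lambda)\to0 .$$
The class of its pushout along $F\to\mathcal A$ is the restriction map. This class is the coboundary of $1\in H^0(\mathcal O_\Gamma)$ for the sequence
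$$0\to\pi^*\mathcal A(-\Lambda)\to\pi^*\mathcal A(\Gamma-\Lambda)\to\mathcal O_\Gamma\to0 .$$
It therefore vanishes in $H^1(\pi^*\mathcal A(\Gamma-\Lambda))$, and $\pi^*F\to\pi^*\mathcal A$ extends to a map $\psi\colon\mathcal G_0\to\pi^*\mathcal A(\Gamma)$. The map $\psi$ is surjective at the generic point of $\Gamma$. Otherwise it would split the pushout on a general fiber, where the class is nonzero.

Take a finite cover $\tau\colon\widetilde T\to T$ with $\widetilde T$ smooth and $\tau^*\Theta$ integral. We divide all intersection numbers on $\widetilde T$ by $\deg\tau$. Let $\mathcal G\subset\tau^*\mathcal G_0$ be the preimage of $\mathcal O(\tau^*\Lambda-\tau^*\Theta)$. Then
$$\mathcal G=\pi^*F+\tau^*\mathcal G_0(-\tau^*\Theta),\qquad c_1(\mathcal G)\equiv H+\varphi f,\qquad2\operatorname{ch}_2(\mathcal G)=H^2 .$$
Put $\gamma=1-\operatorname{mult}_\Gamma\Theta\in(0,1]$. The map $\psi$ sends $\mathcal G$ into $\pi^*\mathcal A(\gamma\tau^*\Gamma)$, surjectively at the generic points of $\tau^*\Gamma$.

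*An upper bound.* Consider the Harder–Narasimhan filtration of $\mathcal G$ with respect to $f$. Let its graded pieces have ranks $r_i$, first Chern classes $r_iD_i$, and decreasing slopes $d_i=D_i\cdot f$. Then $\sum r_id_i=b$, so $d_1>1$.

Bogomolov's inequality holds for semistability with respect to a nonzero nef class [GKP16, Theorem 5.1]. It gives $H^2\le\sum r_iD_i^2$. The Hodge index theorem gives $(D_i-\frac{d_i}bH)^2\le0$. Together they yield
$$\sum r_id_i\,D_i\cdot H\ \ge\ \Big(\frac b2+\frac{\sum r_id_i^2}{2b}\Big)H^2\ \ge\ d_1H^2 .$$
For $u<d_1$, let $\mathcal G_{>u}$ be the step of the filtration with slopes greater than $u$. Let $k(u)$ be its rank, and put $q(u)=c_1(\mathcal G/\mathcal G_{>u})\cdot H$. Since $\sum r_iD_i\cdot H=H^2+\varphi b$, we obtain
$$\int_{-\infty}^{d_1}q(u)\,du=\sum r_i(d_1-d_i)\,D_i\cdot H\le d_1\varphi b.\tag{5.1}$$

*A lower bound.* The sheaf $\pi^*F$ is $f$-semistable of slope zero, so it does not contain $\mathcal G_{>u}$. Hence $\pi^*F\to\mathcal G/\mathcal G_{>u}$ is generically surjective. As $F$ is nef, $q(u)\ge0$.

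Now let $\gamma<u<d_1$. Then $\psi$ kills $\mathcal G_{>u}$, which has two consequences. First, the kernel of $\pi^*F\to\mathcal G/\mathcal G_{>u}$ is a subsheaf of $\pi^*Q$ of rank $k(u)-1$. The $\mathbb Q$-twist $Q^\vee\langle-h\rangle$ is nef, so this kernel has $H$-degree at most $-bh(k(u)-1)$. Second, the cokernel is a torsion sheaf whose divisor contains $\gamma\tau^*\Gamma$. Therefore
$$q(u)\ge b\big(\varphi+h(k(u)-1)+\gamma h\big)\ge b\big(\varphi+\gamma h\,k(u)\big).$$
Substituting in (5.1) and dividing by $b\gamma$ gives
$$\varphi\ \ge\ h\int_\gamma^{d_1}k(u)\,du\ =\ h\sum r_i\max\{d_i-\gamma,0\}\ \ge\ h(b-r-1).\qquad∎$$

### 5.2. The degree estimate

*Proof of Theorem 5.1.* All implied constants are absolute, and $c_0$ is taken large with respect to them. Put $\sigma=\lceil(n\log n)^{1/3}\rceil\ge2$. Both $\sigma^2$ and $(n\log n)/\sigma$ are $O(\theta_n)$.

Let $x\in X$ be a closed point. Apply Proposition 4.1 with $p=1$, $P_1=x$, $e=0$, $H=n(1+1/\sigma)L$ and $H_d=(d+1)L$. No divisor can be separating, so $x$ becomes an lc center for a divisor of class $(n+O(\theta_n))L$. Tie breaking and Nadel vanishing give a section of $E$ that is nonzero at $x$. Thus $|E|$ is base point free.

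*Setup.* Put $\mathcal X=X\times C$, $B=\Delta\times C$ and $N=n+1$. Let $\pi\colon\mathcal X\to C$ be the projection, $f$ a fiber, $\Gamma$ the graph of $\nu$, and $x$ the generic point of $\Gamma$.

The statement is unchanged by finite covers of $C$. We may therefore assume that $h=\deg\nu^*L$ is a large and divisible integer. Put
$$\alpha=h/\lceil n^{1/3}\rceil,\qquad a=2\alpha,\qquad p=4nh,\qquad K=p/\alpha=O(n^{4/3}).$$
Then $ra\le2n^{2/3}h$.

For a coherent sheaf $G$ on $C$, put $w(G)=\deg G+a\operatorname{rk}G$. Since $F$ is globally generated, $w(F)\ge w(G)$ for every subsheaf $G\subset F$. For an effective divisor $D$ with $mL+af-D$ ample, put
$$\mathcal V(D)=\pi_*\big(E\otimes\mathcal J(B+D)\big)\subset V\otimes\mathcal O_C .$$
By (P4), every quotient of $\mathcal V(D)$ has $w\ge0$.

A $d$-dimensional subvariety $T$ dominating $C$ satisfies $(tL+t'f)^d\cdot T\ge d\,t^{d-1}t'$ for $t,t'>0$. Hence Proposition 4.1 applies at $x$, with $e=2$ and any $p$ points of $\Gamma$, to
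$$H=t_0L+\alpha f,\qquad H_d=t_dL+\frac{\alpha}{d^2}f\quad(3\le d\le\sigma),$$
where
$$t_0=\big\lceil N(1+1/\sigma)(2NK)^{1/\sigma}\big\rceil,\qquad t_d=\big\lceil4dK^{1/(d-1)}\big\rceil .$$
We have $t_0=n+O(\theta_n)$. The terms $t_d$ with $d\le1+\log K$ have sum $O(K^{1/2})=O(n^{2/3})$, and the others have sum $O(\sigma^2)$. So the resulting divisor has class
$$D\equiv tL+a'f,\qquad t=n+O(\theta_n),\qquad a'<\tfrac32\alpha .$$

*Case 1: for every choice of the $p$ points, $D$ can be taken to be separating.*

We construct points $P_1,\dots,P_p\in\Gamma$ and effective divisors $D_i$ such that:

- $mL+af-D_i$ is ample;
- $\mathcal J(B+D_i)$ vanishes at $P_1,\dots,P_{i-1}$;
- $\mathcal J(B+D_i)$ equals the maximal ideal near $P_i$.

Given $P_1,\dots,P_{i-1}$, take a separating $D$ for a $p$-tuple containing them. Let $P_i$ be a general point of $\Gamma$. For small $\epsilon>0$, the pair $(\mathcal X,B+(1-\epsilon)D)$ is klt at $P_i$ and is not lc at the earlier points.

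Apply Proposition 4.1 to this pair at the single closed point $P_i$, as in the proof of base point freeness, with $L+f$ in place of $L$ and $N$ in place of $n$. This makes $P_i$ an lc center, using a divisor of class $(n+O(\theta_n))(L+f)$. Tie breaking now gives $D_i$. Its $L$-coefficient is $2n+O(\theta_n)<m$, and its $f$-coefficient is less than $a$ because $h$ is large.

Define $\mathcal V_i\supset\mathcal V(D_i)$ by removing the isolated point $P_i$ from the zero scheme of $\mathcal J(B+D_i)$. By the vanishing in (P4), $\mathcal V_i/\mathcal V(D_i)$ has length one, and evaluation at $P_i$ is nonzero on $\mathcal V_i$.

Let $G_i\subset F$ be the image of $\sum_{j>i}\mathcal V_j$. Let $G_i'$ be the sum of $G_i$ and the image of $\mathcal V(D_i)$. Then $w(G_i')\ge w(G_i)$. Evaluation at $P_i$ vanishes on $G_i'$ but not on $G_{i-1}$, so $G_{i-1}/G_i'$ has length one. Hence $w(G_{i-1})\ge w(G_i)+1$. Since $G_p=0$, we get $w(F)\ge p$, and so
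$$\deg F\ge p-ra\ge2nh .$$

*Case 2: for some choice of the points, the minimal lc center $T\supset\Gamma$ has dimension at most two.*

After tie breaking, there is a log resolution $\mu\colon\widetilde{\mathcal X}\to\mathcal X$ with
$$K_{\widetilde{\mathcal X}}+S+\widetilde B=\mu^*(K_{\mathcal X}+B+D).$$
Here $S$ is a prime divisor mapping onto $T$, and every component of $\widetilde B$ whose image contains $x$ has coefficient less than one. Put $g=\mu|_S$ and $B_S=\widetilde B|_S$. Kawamata–Viehweg vanishing for $\mu$ gives
$$0\to\mathcal J(B+D)\to\mu_*\mathcal O(-\lfloor\widetilde B\rfloor)\to g_*\mathcal O_S(-\lfloor B_S\rfloor)\to0 .\tag{5.2}$$
The middle term is an ideal sheaf that is trivial at $x$. So $\mathcal O_T=g_*\mathcal O_S=g_*\mathcal O_S(-\lfloor B_S\rfloor)$ at $x$. In particular, $T$ is normal at $x$, and (P5) applies with $G=(K_{\mathcal X}+B+D)|_T$.

Take $T'$, $B_{T'}$ and $M$ from (P5). The map $T'\to T$ is an isomorphism at $x$, since $\Gamma$ has codimension at most one in $T$. If $T$ is a surface, then $\Gamma$ has coefficient zero in $\lfloor B_{T'}\rfloor$. Indeed, its coefficient in $B_{T'}$ is less than one because $(S,B_S)$ is sub-klt over $x$, and it is nonnegative by the inclusion in (P5).

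On $T'$ put
$$\Lambda=E+af-\lfloor B_{T'}\rfloor-K_{T'/C},\qquad H'=(m-t)L+(a-a')f+M .$$
Then $\Lambda\equiv H'+\{B_{T'}\}$, and $H'$ is nef and big.

Twist (5.2) by $E$ and push forward to $C$. By (P4) and (P5), there is a sheaf $\mathcal V(D)\subset\mathcal V'\subset V\otimes\mathcal O_C$ with
$$\mathcal V'/\mathcal V(D)=\pi_*\mathcal O_{T'}(K_{T'/C}+\Lambda-af).$$
Evaluation along $\Gamma$ kills $\mathcal V(D)$, and on this quotient it agrees generically with restriction from $T'$ to $\Gamma$. This restriction is nonzero. That is clear if $T=\Gamma$, and otherwise it holds because $\Lambda\cdot f\ge m-t\ge2$.

Let $F_T$ be the image of $\mathcal V'$ in $F$, taken modulo the image of $\mathcal V(D)$ and then modulo torsion. It is a quotient of $\mathcal V'/\mathcal V(D)$ of rank at most $r$ through which the restriction factors, and $w(F)\ge w(F_T)$.

If $T=\Gamma$, then $w(F_T)=\deg\Lambda\ge(m-t)h$. If $T$ is a surface, then $H'\cdot f\ge(m-t)\delta>r+1$ and $H'\cdot\Gamma\ge(m-t)h$, and we apply Lemma 5.2 to $F_T$ twisted by $af$. In both situations,
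$$\deg F\ \ge\ \Big(m-t-\frac{r+1}\delta\Big)h-ra\ \ge\ \Big(m-n-\frac r\delta-c_0\theta_n\Big)h .\qquad∎$$

*Proof of Theorems 1.2 and 1.3.* Take $c=c_0+2$. It suffices to prove Theorem 1.3. Let $W\not\subset\Sigma$, and let $Z$ be given by Proposition 2.2. Since $Z\not\subset\Sigma$, Lemma 2.3 gives condition (1) with $a=n/\rho+1$.

Put $U=W\setminus\Sigma$. For curves meeting $U$, Theorem 5.1 gives
$$\deg F\ge\min\{2n,\ n/\rho+2\}\cdot\deg\nu^*L=(a+1)\deg\nu^*L .$$
This is condition (2), so $W$ is $L$-positive. ∎

## 6. Examples and questions

**Example 6.1.** On $\mathbb P^n$ with $L=\mathcal O(1)$, the members of $|K_X+(3n-2)L|$ have degree $2n-3$ and contain lines. So neither the coefficient $3$ in Theorem 1.2 nor the uniform toric bound $3n-1$ for $n\ge4$ can be lowered. For Gorenstein toric threefolds other than $\mathbb P^3$, Theorem 1.4 replaces the system $|K_X+9L|$ of [MY24] by $|K_X+8L|$.

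**Example 6.2.** The toric arguments in [MY24] and in Section 3 rest on the nefness of $M_E\otimes L$. This fails in general. Let $X$ be a product of elliptic curves with the product principal polarization $L$, and let $E=mL$ with $m\ge2$. On a factor, $M_E$ has a direct summand of slope $-m/(m-1)<-1$. Theorem 5.1 is the substitute for this nefness.

The statement one would most like is the following, and we do not prove it.

**Question 6.3.** In the setting of Theorem 1.2 with $n\ge4$, is $|E|$ strongly hyperbolic for all $m\ge3n-1$?

For large $n$, our results locate the possible obstruction. If $m\ge3n-1$ and $r\le n-1$, then Theorem 5.1 gives $\deg F\ge(n-c_0\theta_n)\deg\nu^*L$. By Proposition 2.2, the answer is therefore positive unless $X$ contains a subvariety $Z$ for which $K_{Z'}+(n-c\theta_n)L$ is not pseudoeffective. By Lemma 2.3, such a $Z$ has codimension $O(\theta_n)$ and is covered by rational curves of $L$-degree $1+o(1)$.
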